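\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\ii}{{\mathbf i}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fw}{{\mathfrak w}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\out}{\mathrm{out}}
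\newcommand{\inn}{\mathrm{in}}

\begin{document}
\title{Orbit types of topological circle actions on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a continuous circle action on a topological $4$-manifold has at most four orbit types near each fixed point, which settles a problem of Kwasik and Schultz. No regularity of the action or of its orbit space is assumed. As an application, a closed oriented $4$-manifold with even intersection form and nonzero signature, such as the $E_8$-manifold or the $K3$ surface, admits no nontrivial continuous circle action. The main step is a nontriviality theorem for fundamental groups of generalized $3$-orbifolds.
\end{abstract}

\maketitle

\section{Introduction}

By a {\it topological circle action} we mean an effective continuous action of $S^1$ on a connected topological $4$-manifold. If the action is locally linear, then near a fixed point there are at most four orbit types: the fixed one, the free one, and one for each of two coordinate planes. Fintushel's classification \cite{F} rests on this fact. Whether it holds for all topological actions is a problem of Kwasik and Schultz. It is recorded in Edmonds' survey \cite[\S 2]{E}, together with the question whether Freedman's $E_8$-manifold admits a circle action. Homology alone cannot decide it, since the cone on a Seifert fibered homology sphere is a homology $4$-manifold whose circle action may have any number of orbit types.

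Our starting point is an argument of Chen \cite{C} for smooth Seifert fibered $4$-manifolds. He shows that if the fiber has finite order in the fundamental group, then the base $3$-orbifold contains a bad or spherical $2$-suborbifold on which the Euler class is nonzero. He then erases singular circles of the base and reaches a contradiction by gauge theory. We apply this comparison of fiber and base near a fixed point. A punctured neighborhood of an isolated fixed point is Seifert fibered, and its small fibers are null-homotopic. If the base were an ordinary orbifold, Chen's argument would give a $2$-suborbifold of positive Euler characteristic meeting every singular arc, which would bound the number of arcs.

For a topological action the base is only a {\it generalized $3$-orbifold}: it is a homology manifold, and its singular arcs may be wild. (Definitions are in Section 2.) The geometrization theorem and the equivariant sphere theorem, on which \cite{C} relies, are then unavailable. Most of this paper is devoted to a substitute for them.

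\subsection{Local constraints}

\begin{theorem}\label{main}
Every fixed point of a topological circle action has an invariant neighborhood containing at most four orbit types.
\end{theorem}

After all but three singular arcs of the base are erased, this follows from the next theorem.

\begin{theorem}\label{orb}
Let $Y$ be a connected generalized $3$-orbifold with two ends, such that $H_2(Y;\K)\cong\K$ for every prime field $\K$. Suppose that its singular set consists of three lines, each joining the two ends, with pairwise coprime multiplicities $m_1,m_2,m_3>1$. Then the meridian of each line is nontrivial in $\pi_1^{orb}(Y)$.
\end{theorem}

\noindent{\bf Remarks:}
(1) The model case is $S^2(m_1,m_2,m_3)\times\R$. Its fundamental group is perfect, so abelian and solvable covers give no information. We detect the meridians by a representation in $SO(3)$.

(2) We do not assume or prove that $Y$ is the cell-like image of a $3$-manifold.

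\subsection{Intersection forms}

Huck \cite{Hu} and Huck--Puppe \cite{HP} extended Fintushel's restrictions on the intersection form to topological actions, under the hypothesis that the conclusion of Theorem \ref{main} holds (cf. \cite[\S 2]{E}). That hypothesis can now be removed.

\begin{theorem}\label{form}
If a closed oriented topological $4$-manifold admits a topological circle action, then its intersection form is an orthogonal sum of copies of $\langle 1\rangle$, $\langle -1\rangle$ and the hyperbolic plane.
\end{theorem}

\begin{corollary}\label{cor}
A closed oriented $4$-manifold with even intersection form and nonzero signature, in particular the $E_8$-manifold or the $K3$ surface, admits no topological circle action. A closed simply connected $4$-manifold with vanishing Kirby--Siebenmann invariant admits one if and only if it is homeomorphic to a connected sum of copies of $S^4$, $\pm\C P^2$ and $S^2\times S^2$.
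\end{corollary}

\noindent{\bf Remarks:}
For smooth actions, the vanishing of the signature is due to Atiyah--Hirzebruch \cite{AH} in the spin case and to Herrera \cite{He} for even forms. We do not address Schultz's question whether a topological circle action forces the Kirby--Siebenmann invariant to vanish.

\subsection{Surfaces and representations}

The proof of Theorem \ref{orb} has three parts. In Section 3 we show that the fundamental group of a two-ended generalized $3$-manifold, modulo its largest rationally perfect subgroup, splits over a surface group (or a finite group) separating the ends. The finiteness argument there is that of Jaikin-Zapirain and Linton \cite{JL}. The way surface groups arise follows Kapovich and Kleiner \cite{KK}, and the statement is modeled on Pardon's use of incompressible surfaces in \cite{P}. In Section 4 we use such splittings to cut the orbifold into two pieces of finite type. In Section 5 we match representations of the pieces after a twist along a curve in the surface, as in Goldman's flows \cite{G}, and we count solutions by circle-equivariant localization. The count is a version of Howie's proof of the Scott--Wiegold conjecture \cite{Ho}, which descends from the degree argument of Gerstenhaber and Rothaus \cite{GR}.

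\section{Generalized $3$-orbifolds}

A {\it generalized $3$-manifold} is a Euclidean neighborhood retract (ENR) with the local integral homology of $\R^3$. Ours are always oriented. Throughout, $\K$ is any prime field. For a generalized $3$-manifold $V$ and a local system $M$, Poincar\'e duality $H^i_c(V;M)\cong H_{3-i}(V;M)$ holds \cite{Bre}. Let $H^*_\infty(V;M)$ be the direct limit of the cohomology of complements of compact sets. We have exact sequences
\begin{gather}
H^i_c(V;M)\to H^i(V;M)\to H^i_\infty(V;M)\to H^{i+1}_c(V;M),\label{ends}\\
H^0_c(A)\to H_2(V\setminus A)\to H_2(V)\to H^1_c(A)\to H_1(V\setminus A),\label{alex}
\end{gather}
where $A\subset V$ is closed. If $V$ is connected and noncompact, then $H^i(V;M)=0$ for $i\geq 3$ and all $M$. So the chain complex of a regular cover is equivalent to a projective complex of length $2$. Closed graphs do not locally separate $V$, and paths can be approximated by embedded paths which avoid a given closed graph except at their endpoints (cf. \cite[\S 26]{Da}).

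Let $\Z_m$ act on a generalized $3$-manifold $\Sigma$, preserving orientation and freely off a fixed arc. Then $V=\Sigma/\Z_m$ is an ENR \cite{Co}, and it is a generalized $3$-manifold. Indeed, at a point $y$ of the arc, comparison with Borel cohomology gives an exact sequence
$$
H^i(V,V\setminus y)\to H^{i-3}(B\Z_m)\to \tilde H^{i-1}(B\Z_m)\to H^{i+1}(V,V\setminus y).
$$
The middle map is multiplication by a class of degree $2$. This class is a generator because $V$ is finite-dimensional, so $H^*(V,V\setminus y)$ is $\Z$ in degree $3$.

A {\it generalized $3$-orbifold} is a generalized $3$-manifold with a closed $1$-manifold $A$, the singular set, along which such charts are given. The order $m$ is the multiplicity. The group $\pi_1^{orb}$ is the quotient of the fundamental group of the complement of $A$ by the loops which lie in a chart and lift to it. A {\it meridian} is a small loop linking $A$ once; it generates the local group. Erasing components of $A$ gives another generalized $3$-orbifold. Duality and \eqref{ends} hold with coefficients in any $\Q[\pi_1^{orb}]$-module, and the groups involved do not change when we erase components whose meridians act trivially.

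\begin{lemma}\label{thin}
Let $V$ be a generalized $3$-manifold.
\begin{itemize}
\item[(1)] Let $B,B'\subset V$ be open with $\overline B\subset B'$, and let $L\subset V$ be a compact graph. Then $L$ has a neighborhood $N$ such that, for every $\K$, the image of $H_2(B\cup N;\K)$ in $H_2(V;\K)$ lies in the image of $H_2(B';\K)$.
\item[(2)] Suppose $V$ is connected and noncompact, $J\subset V$ is compact and connected, and $V\setminus J$ has no relatively compact component. Then $J$ has arbitrarily small connected open neighborhoods $X$ with $H_2(X;\K)\to H_2(V;\K)$ injective for every $\K$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) A small $N$ deforms into $L$ by a homotopy which keeps $N\cap B$ inside $B'$. So $H_2(N,N\cap B)\to H_2(V,B')$ factors through $H_2(L,L\cap B')=0$.

(2) Cover the frontier of a small compact neighborhood of $J$ by finitely many compact connected subsets of $V\setminus J$, and join each to infinity by a proper ray in $V\setminus J$. Remove these sets from the interior of the neighborhood. The complement of the result has no compact component, so \eqref{alex} applies. Take the component containing $J$.
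\end{proof}

\noindent{\bf Proof of Theorem \ref{main}, assuming Theorem \ref{orb}}

\vspace{1mm}

Let $x$ be a fixed point. We use the following facts from \cite{Bo}. There are finitely many orbit types near $x$. The fixed sets of $S^1$ and of each $\Z_p$, $p$ prime, are cohomology manifolds of positive even codimension, hence points or surfaces near $x$.

If $x$ lies on a surface fixed by $S^1$, that surface is locally the fixed set of every $\Z_p$, and there are two orbit types. So let $x$ be isolated. A circle action on a surface is a rotation near an isolated fixed point. Hence the nonfree orbits near $x$ fill finitely many discs through $x$, each with constant isotropy $\Z_{m_i}$ off $x$. The $m_i$ are pairwise coprime, since the fixed set of $\Z_p$ is locally a single disc. Suppose there are at least three discs.

Choose small connected invariant neighborhoods $W'\subset W$ of $x$ such that $W'$ lies in a ball in $W$. A slice $\Sigma$ at a nonfixed point is a generalized $3$-manifold, because $\Sigma\times\R$ is a manifold. So $Y'=(W'\setminus x)/S^1$ is a generalized $3$-orbifold, and $x$ determines one of its ends. Loops in $Y'$ lift to $W'\setminus x$ and are therefore null-homotopic in $(W\setminus x)/S^1$. Thus $2$-cycles and loops in $Y'$ have zero intersection number. By \eqref{ends}, $H^1_c(Y';\K)$ consists of the coboundaries of locally constant functions on the ends.

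Remove from $Y'$ a closed connected set which is a neighborhood of all ends other than $x$ and misses a neighborhood of $x$. Let $Y$ be the remaining component adjacent to $x$. By \eqref{alex}, $H_2(Y;\K)\cong\K$, and $Y$ has two ends. Erase the singular set except for three lines which converge to $x$. Then $Y$ satisfies the hypotheses of Theorem \ref{orb}.

A small exceptional orbit lies in a punctured ball over $Y$, so it is null-homotopic there. Its image in $\pi_1^{orb}(Y)$ generates the local group of the corresponding line. This contradicts Theorem \ref{orb}. \qed

\vspace{2mm}

\noindent{\bf Proof of Theorem \ref{form} and Corollary \ref{cor}}

\vspace{1mm}

By \cite{Hu,HP}, if each fixed point has an invariant neighborhood with at most four orbit types, then the intersection form on $H^2/\mathrm{torsion}$ is an orthogonal sum of forms of rank $1$ and $2$. With Theorem \ref{main} this gives Theorem \ref{form}. The corollary follows from Freedman's classification \cite{Fr}, since the listed connected sums carry smooth circle actions \cite{F}. \qed

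\section{Splitting along surface groups}

In this section $C_0$ is a connected generalized $3$-manifold with exactly two ends, such that
\begin{equation}\label{hyp}
H^1_c(C_0;\Q)\to H^1(C_0;\Q)\ \text{ is zero}.
\end{equation}
A finite group $G$ acts effectively on $C_0$, preserving the orientation and each end, and $C=C_0/G$. Let $\rad(C_0)$ be the largest subgroup of $\pi_1(C_0)$ with vanishing first rational homology. It is characteristic. Let $U$ be the corresponding cover, with deck group $\Gamma_0$, and let $\Gamma$ be the group of all lifts of $G$ to $U$.

We have $H_1(U;\Q)=0$. Every nontrivial finitely generated subgroup of $\Gamma_0$ maps onto $\Z$; that is, $\Gamma_0$ is locally indicable. A {\it virtual surface group} is a group containing the fundamental group of a closed aspherical surface with finite index. We use two results.
\begin{itemize}
\item The rational group algebra of a locally indicable group embeds in a division ring \cite{JLA}.
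\item A group $S$ of type $FP_2$ over $\Q$ with $H^2(S;\Q S)$ one-dimensional is a virtual surface group \cite{Bow}.
\end{itemize}

\begin{theorem}\label{split}
There are a decomposition $\Gamma=\Gamma_-*_S\Gamma_+$, possibly trivial, and connected open neighborhoods $X_\pm$ of the two ends of $C$, such that $\Gamma_\pm$ contains the stabilizer of a component of the preimage of $X_\pm$. Moreover:
\begin{itemize}
\item[(1)] If $U$ has more than one end, then $S$ is finite.
\item[(2)] If $U$ has one end, then $U$ is $\Q$-acyclic, $S$ is a virtual surface group, and $U/\Gamma_\pm$ has exactly two ends. One has a copy of $X_\pm$ as a neighborhood. At the other, the cohomology at infinity with coefficients in any $\Q\Gamma_\pm$-module $M$ is naturally $H^*(S;M)$.
\end{itemize}
\end{theorem}

Let $\Theta$ be the nerve of a $\Gamma$-invariant locally finite cover of $U$ by connected relatively compact open sets. Then $H^1(\Theta;\Q)=0$, and we use $\Theta$ to describe ends of quotients of $U$. Choose two rays in $\Theta$ which project to proper rays running out the two ends of $\Theta/\Gamma$. Let $\partial$ be the set of their $\Gamma$-translates. Each element of $\partial$ has type $+$ or $-$.

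Let $S\leq\Gamma$, and let $K$ be a finite set of vertices. A component of $\Theta\setminus SK$ is {\it deep} if it meets infinitely many $S$-orbits. Each ray in $\partial$ eventually lies in a deep component, and this defines a partition $\cP(S,K)$ of $\partial$.

Conversely, every deep component contains the tail of a ray. To see this, note that every vertex either lies in a component of $\Theta\setminus\Gamma K$ containing a tail, or is joined to one by a translate of one of finitely many paths. The translates which meet $SK$ cover only finitely many $S$-orbits.

Until the proof of Theorem \ref{split}, assume that $U$ has one end. Then $H_2(U;\Q)=H^1_c(U;\Q)=0$, so $U$ is $\Q$-acyclic.

\begin{lemma}\label{core}
Let $S\leq\Gamma$ be finitely generated. Then $\cP(S,K)$ is independent of $K$ for large $K$. Its parts, the {\em sides} of $S$, fall into finitely many $S$-orbits and have finitely generated stabilizers in $S$.

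If two sides are $S$-invariant, then there are no others and $S$ is a virtual surface group. In that case the inverse systems $H_i(U\setminus SK;\Q)$, for $K\subset U$ compact, are pro-zero for $i>0$.
\end{lemma}

\begin{proof}
Passing to a subgroup of finite index, we may assume $S\leq\Gamma_0$. The trivial group has one side, so let $S\neq 1$. A deep component has nontrivial stabilizer. Otherwise it and a translate would be disjoint infinite sets with finite boundary.

The group $S$ has rational cohomological dimension at most $2$. So there is a resolution $0\to P\to\Q S^n\to\Q S\to\Q\to0$ with $P$ projective. Embed $\Q S$ in a division ring $\mathcal D$. No nontrivial element of $S$ fixes a nonzero element of $\mathcal D$, so $H^0_\infty(U/S;\mathcal D)=0$. Hence $H_2(S;\mathcal D)\cong H^1_c(U/S;\mathcal D)$ embeds in $H^1(S;\mathcal D)$, which is finite-dimensional. Therefore $\mathcal D\otimes P$ is finite-dimensional. Write $P$ as a summand of a free module. Its elements then involve only finitely many coordinates, so $P$ is finitely generated. Thus $S$ is of type $FP$ over $\Q$.

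For an injective $\Q S$-module $M$ there are natural isomorphisms
\begin{align*}
\varinjlim_K\Hom_S(\tilde H_i(U\setminus SK;\Q),M)&\cong H^{i+1}_c(U/S;M)\cong H_{2-i}(S;M)\\
&\cong\Hom_S(H^{2-i}(S;\Q S),M).
\end{align*}
The outer functors are left exact, so they agree for all $M$. By Yoneda's lemma, the system $\tilde H_i(U\setminus SK;\Q)$ is pro-isomorphic to $H^{2-i}(S;\Q S)$.

For $i=0$ this system is pro-isomorphic to the system of augmentation kernels of $\Q[\cP(S,K)]$, whose bonding maps are onto. So the partitions stabilize, and the stable kernel is the finitely presented module $H^2(S;\Q S)$. The permutation module on the sides is therefore finitely presented. This gives finitely many orbits and finitely generated stabilizers.

The orbits of sides are the ends of $U/S$. The summand of $H^1_\infty(U/S;\Q)$ belonging to a side $\fh$ contains $H^1(\mathrm{Stab}_S(\fh);\Q)$, which is nonzero by local indicability. By \eqref{ends} and duality, $\dim H^1_\infty(U/S;\Q)\leq 2b_1(S)$. Two invariant sides exhaust this bound, so there is no third. Then $H^2(S;\Q S)$ is one-dimensional and $S$ is a virtual surface group. In particular $H^0(S;\Q S)=H^1(S;\Q S)=0$, which gives the last assertion.
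\end{proof}

A nonempty proper subset $\fh\subset\partial$ is a {\it half-space} if, for some $S\leq\Gamma$, it is a part of $\cP(S,K)$ for all large $K$. It is a {\it wall} if its complement $\fh^c$ is also a half-space.

In this definition one may replace $S$ by $\mathrm{Stab}_S(\fh)$, because that group has finitely many orbits on the edges leaving the corresponding component. One may also replace $S$ by the full stabilizer $S_\fh\leq\Gamma$, which contains $\mathrm{Stab}_S(\fh)$ with finite index. Indeed, take a path joining tails, outside $\Gamma K$, of a ray in $\fh$ and a ray in $\fh^c$. Each of its $S_\fh$-translates contains one of those edges. For large $K$ we write $O(\fh,K)$ for the component of $\Theta\setminus S_\fh K$ corresponding to $\fh$.

\begin{lemma}\label{noncross}
Let $\fh$ be a half-space disjoint from a nonempty $S$-invariant subset of $\partial$. For every finite $K$ there is $K'$ such that $O(\fh,K')$ misses $SK$. In particular, $\fh$ lies in one part of $\cP(S,K)$.
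\end{lemma}

\begin{proof}
Fix $O=O(\fh,K_0)$. Enlarge $K$ so that it is connected and contains a vertex far out on a ray of the invariant subset. Every $S$-translate of $K$ then has a vertex outside $O$. If it also meets $O$, it meets $S_\fh K_0$. The $\Gamma$-translates of $K$ which meet $S_\fh K_0$ lie in a set $S_\fh K'$.
\end{proof}

\begin{lemma}\label{compress}
{\em(1)} Let $O$ be a connected $S$-invariant full subgraph of $\Theta$, with finitely many $S$-orbits of edges leaving it. Then the components of $\Theta\setminus O$ fall into finitely many $S$-orbits and have finitely generated stabilizers in $S$.

{\em(2)} The complement of a half-space $\fc$ is a disjoint union of walls with finitely generated stabilizers, which fall into finitely many $S_\fc$-orbits. Every half-space disjoint from $\fc$ lies in one of these walls.
\end{lemma}

\begin{proof}
(1) Let $O'$ be such a component. Call two edges from $O'$ to $O$ adjacent if they lie in a triangle. The resulting graph is connected. Otherwise the indicator of one of its components would be a cocycle which is nonzero on a loop through $O$ and $O'$, contradicting $H^1(\Theta;\Q)=0$. The stabilizer of $O'$ acts properly and cocompactly on this graph, so it is finitely generated.

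(2) Apply (1) to $O=O(\fc,K)$ and $S=S_\fc$. The rays ending in a component $O'$ form a union of sides of its stabilizer. Let $\fw$ be one of these sides, and let $S'$ be its finitely generated stabilizer in that group. Then $\fw$ is an invariant side of $S'$. Since $S'\leq S_\fc$, the set $\fc$ lies in a second invariant side. By Lemma \ref{core} there are no others, so $\fw$ is a wall. By Lemma \ref{noncross}, a half-space disjoint from $\fc$ lies in one side of $S'$.
\end{proof}

Two subsets of $\partial$ are {\it nested} if one of them or its complement is contained in the other or its complement.

\begin{lemma}\label{nest}
There is a $\Gamma$-invariant family of pairwise nested walls, with finitely many orbits and finitely generated stabilizers, which separates every ray of type $-$ from every ray of type $+$.
\end{lemma}

\begin{proof}
We first find a family $\cF$ which need not be nested. Choose $K$ so that $\Gamma K$ separates the two types. Apply Lemma \ref{compress}(1) to the components of $\Theta\setminus\Gamma K$ containing rays of type $-$. This gives finitely many conjugacy classes of finitely generated subgroups, such that any two rays of different types lie in different sides of one of the subgroups. Apply Lemma \ref{compress}(2) to those sides. We obtain an invariant family $\cF$ of walls, with finitely many orbits, which separates the two types. Close it under complements.

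Choose components $O_\fk=O(\fk,K_\fk)$ equivariantly for $\fk\in\cF$. A given edge leaves only finitely many of them.

For $\xi\in\partial$, consider the members of $\cF$ not containing $\xi$, with the equivalence relation generated by having nonempty intersection. Call the union of an equivalence class a {\it $\xi$-cluster}.

{\it Clusters are pairwise nested.} If no member of $\cF$ separates $\xi$ from $\eta$, they have the same clusters, and these are disjoint. Otherwise let $\eta\in\fk$ and $\xi\notin\fk$. One $\xi$-cluster contains $\fk$, and one $\eta$-cluster contains $\fk^c$. These two cover $\partial$. Every other $\xi$-cluster lies in $\fk^c$, and every other $\eta$-cluster lies in $\fk$. The claim follows.

{\it Clusters are half-spaces and fall into finitely many orbits.} For a $\xi$-cluster $\fc$, let $O_\fc$ be the union of the $O_\fk$ with $\fk\in\cF$ and $\fk\subset\fc$. Suppose a given edge leaves $O_\fc$, ending at a vertex $y\notin O_\fc$. It leaves one of finitely many $O_{\fk_0}$, where $\fk_0\subset\fc$. For each possible $\fk_0$, fix $\eta\in\fk_0$ and a path from $y$ to a far point of $\eta$. A wall $\fk\in\cF$ containing $\eta$ but not $\xi$ lies in $\fc$, so this path contains an edge leaving $O_\fk$. There are thus finitely many possibilities for the set of such walls. That set and $\fk_0$ determine $\fc$.

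So the pairs consisting of a cluster $\fc$ and an edge leaving $O_\fc$ fall into finitely many orbits. Hence $\fc$ is a union of parts of $\cP(S_\fc,K)$ for large $K$. By Lemma \ref{noncross}, each member of $\cF$ contained in $\fc$ lies in one part. As these members form one equivalence class, $\fc$ is a single part.

Now take all the walls which Lemma \ref{compress}(2) assigns to clusters. They are the maximal half-spaces disjoint from a given cluster, so the family is invariant. If $\cF$ separates $\xi$ from $\eta$, then $\eta$ lies in a $\xi$-cluster $\fc$, and $\xi$ lies in one of the walls in $\fc^c$.

It remains to show that walls $\fw,\fw'$ assigned to clusters $\fc,\fc'$ are nested. If $\fc\cup\fc'=\partial$, they are disjoint. Otherwise, up to symmetry, $\fc'\subset\fc$ or $\fc\cap\fc'=\emptyset$. In the first case $\fw$ misses $\fc'$. In the second, the half-space $\fc'$ lies in $\fw$ or in $\fw^c$. Either way one of the half-spaces $\fw,\fw^c$ misses $\fc'$, so it is contained in $\fw'$ or disjoint from it.
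\end{proof}

\noindent{\bf Proof of Theorem \ref{split}}

\vspace{1mm}

If $U$ has one end, take the family of Lemma \ref{nest}. Otherwise Dunwoody's theorem \cite{D2} gives a set of vertices, infinite with infinite complement and with finite coboundary, which is nested with all its translates. Take the family of subsets of $\partial$ which these translates define.

In both cases only finitely many members separate two given rays. So the family is dual to a $\Gamma$-tree $\mathcal T$ \cite{D1}, in which each ray determines a vertex and each edge has rays on both sides. Subdivide $\mathcal T$ to remove inversions. For large $K$, all rays in one component of $\Theta\setminus\Gamma K$ determine the same vertex. Hence the stabilizers of these components fix vertices, and the vertices determined by rays of one type form a single $\Gamma_0$-orbit.

By \eqref{hyp}, a homomorphism $\Gamma_0\to\Q$ which vanishes on these stabilizers is zero. So the finite graph $\mathcal T/\Gamma_0$ is a tree, and so is $\mathcal T/\Gamma$.

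The two types give different orbits of vertices. If $U$ has one end, this is part of Lemma \ref{nest}. Otherwise $\Gamma_0$ acts freely on the edges. If the two orbits coincided, $\mathcal T/\Gamma_0$ would have a leaf carrying no ray. Its group is a quotient of $\Gamma_0$ in which the stabilizers above die. It is therefore finitely generated and has no nonzero homomorphism to $\Q$. Being a subgroup of $\Gamma_0$, it is trivial. Then $\mathcal T$ has a leaf carrying no ray, which is impossible.

Choose an edge of $\mathcal T/\Gamma$ which separates the two types, and collapse all the others. This gives the decomposition and proves (1).

In case (2), $S$ is the stabilizer of a wall, and Lemma \ref{core} shows that it is a virtual surface group. Let $\fw$ be its side facing away from the vertex of $\Gamma_-$. The rays at that vertex run out the copy of $X_-$ in $U/\Gamma_-$. All other rays lie in $\Gamma_-$-translates of $\fw$, so by Lemma \ref{noncross} they run out one further end. By the same lemma, the components of the sets $\Theta\setminus\Gamma_-K$ which contain $\fw$ are cofinal with the sets $O(\fw,K)$. This end therefore has a basis of neighborhoods $O/S$, where the sets $O\subset U$ form a pro-acyclic system by Lemma \ref{core}. The spectral sequences of $O\to O/S$ give $\varinjlim H^*(O/S;M)=H^*(S;M)$. The case of $\Gamma_+$ is the same. \qed

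\section{Cutting the orbifold}

Let $Y$ be as in Theorem \ref{orb}, with meridians $\mu_1,\mu_2,\mu_3$. Suppose for a contradiction that $\mu_1=1$ in $\pi_1^{orb}(Y)$. Let $\sigma$ be an integral $2$-cycle dual to the coboundary of a function equal to $0$ near one end and $1$ near the other. It spans $H_2(Y;\K)$, and it has intersection number $1$ with each suitably oriented singular line.

Choose a compact connected set $K$ which carries $\sigma$ and the null-homotopy of $\mu_1$, such that $Y\setminus K$ has no relatively compact component. Let $\alpha_i$ be a compact segment of the $i$-th line whose interior contains the intersection of that line with $K$. Denote the six endpoints by $y_j$.

\begin{lemma}\label{handle}
There is a one-ended generalized $3$-manifold $X$, containing a copy of a neighborhood of $K\cup\bigcup\alpha_i$, with $H_2(X;\K)=\K\sigma$ for all $\K$. It contains a circle $\beta$, disjoint from the $\alpha_i$, with $\sigma\cdot\beta=1$. It also contains disjoint proper rays $\gamma_j$ starting at the $y_j$ and otherwise disjoint from $K$, $\beta$ and the $\alpha_i$.
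\end{lemma}

\begin{proof}
Choose disjoint closed connected neighborhoods of the two ends of $Y$, missing $K$ and the $\alpha_i$. Let $B'$ be their complement. By \eqref{alex}, $H_2(B';\K)=\K\sigma$.

Join the interiors of the two neighborhoods by an arc. Farther out in each of them choose a small embedded circle bounding a small singular disc. Let $X_1$ be the double cover of the complement of the two circles, defined by intersection numbers with the discs modulo $2$. It is trivial over $B'$ and the arc. Identify $B'$ with one of its lifts.

Travel along the arc in this sheet, pass to the other sheet by linking one circle, travel back, and return by linking the other circle. The resulting loop meets $\sigma$ once algebraically. Approximate it by an embedded circle $\beta$ missing the $\alpha_i$.

Apply Lemma \ref{thin}(1) to a small neighborhood $B$ of $K$ and to $L=\beta\cup\bigcup\alpha_i$. Then apply Lemma \ref{thin}(2) to $K\cup L$. This gives a relatively compact open set $X\subset X_1$ with $H_2(X;\K)=\K\sigma$. Since $\sigma\cdot\beta=1$, the map $H^1_c(X;\K)\to H^1(X;\K)$ is injective, so $X$ has one end. For the $\gamma_j$, take the initial parts in $X$ of rays running from the $y_j$ to infinity in $X_1\setminus K$.
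\end{proof}

Put $X^*=X\setminus\bigcup\gamma_j$, and regard it as an orbifold whose singular set consists of the interiors of the $\alpha_i$. By \eqref{alex}, we again have $H_2(X^*;\K)=\K\sigma$, and $X^*$ has one end.

\subsection{The surface at infinity}

Let $J\subset X$ be a compact connected set containing $K$, $\beta$ and a neighborhood of the $\alpha_i$. By \eqref{alex}, $H_2(X\setminus J;\K)$ is spanned by one class, which can be represented outside any compact set. Let $\Omega$ be the union of $X\setminus J$ and a small neighborhood of the rays.

Let $\Pi$ be the free product of the local groups at the six points $y_j$. We define a branched $\Pi$-cover of $\Omega$. Over a neighborhood of a short initial arc of $\gamma_j$, induce it from the orbifold chart of $Y$ at $y_j$. Over a neighborhood of the rest of $(X\setminus J)\cup\bigcup\gamma_j$, take the trivial cover. Identify the two over an evenly covered neighborhood of the end of the short arc. The branch set is the original singular line near each $y_j$. We call its part outside the $\alpha_i$ the {\it tails}. Let $\tilde\Omega$ be the associated cover with the finite group $G=\Pi^{ab}$. It is a generalized $3$-manifold, and it is trivial over $X\setminus J$.

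Apply Lemma \ref{thin}(1) in $\tilde\Omega$, taking for $B'$ the preimage of $X\setminus J$, for $B$ the preimage of a smaller neighborhood of infinity, and for $L$ the preimage of long initial segments of the rays. We obtain an open set $\Omega_0\subset\Omega$, containing the rays and with compact complement in $X$, such that every $2$-cycle over $\Omega_0$ is homologous in $\tilde\Omega$ to cycles outside any compact set. Such a cycle has zero intersection number with every loop, over every $\K$.

Choose a compact connected set $J^*\subset X^*$ containing $X\setminus\Omega_0$, $K$ and a neighborhood of $\beta$, such that $C'=X^*\setminus J^*$ is connected. Adding subarcs, we may assume that $J^*$ meets each $\alpha_i$ in an interval. By \eqref{alex}, $C'$ has two ends, and we label the one at $J^*$ by $-$. The $\alpha_i$ meet $C'$ in six lines joining its ends, and their local groups generate $G$. So the preimage $C_0'\subset\tilde\Omega$ of $C'$ is connected and has two ends.

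By the previous paragraph, $C_0'$ satisfies \eqref{hyp} over every $\K$. Thus $H_2(C_0';\K)$ is always spanned by the integral class separating the ends, and $H_1(C_0';\Z)$ is torsion-free. Theorem \ref{split} gives $U'$, $X'_\pm$ and $\Gamma'=\Gamma'_-*_{S'}\Gamma'_+$.

The kernel of $\Pi\to G$ is free, so the monodromy induces a homomorphism $\Gamma'\to\Pi$ with torsion-free kernel. Hence a finite subgroup of $\Gamma'$ embeds in a conjugate of one factor of $\Pi$. Each $\mu_i$, regarded as an element of $\Gamma'_-$, fixes a lift of a line joining the two ends. It therefore fixes vertices of both types in the Bass--Serre tree, and so it is conjugate in $\Gamma'_-$ into $S'$.

Since the $m_i$ are coprime, the image of $S'$ in $\Pi$ does not lie in a conjugate of one factor. So $S'$ is infinite, and we are in case (2) of Theorem \ref{split}. For the same reason, $S'$ has no nontrivial finite normal subgroup. Being a virtual surface group, it is the fundamental group of a closed $2$-orbifold, each of whose local groups has order dividing one of the $m_i$.

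Form the generalized $3$-orbifold
$$
Z=(J^*\cup X'_-)\cup_{X'_-}U'/\Gamma'_-,
$$
in which all lifts of tails are erased. The map $C'\to B\Gamma'$ is a rational homology equivalence. So there is a Mayer--Vietoris sequence with rational coefficients
$$
0\to H_2(S')\to H_2(Z)\oplus H_2(\Gamma'_+)\to H_2(X^*)=\Q.
$$
Here $H_2(\Gamma'_+)\neq0$, because $X'_+$ carries the generator of $H_2(C')$. Also $\sigma\neq0$ in $H_2(Z)$, and $\dim H_2(S')\leq1$. It follows that $H_2(Z;\Q)=\Q\sigma$ and that the $2$-orbifold of $S'$ is orientable.

\subsection{The surface around $\beta$}

By Lemma \ref{thin}, $\beta$ has a connected open neighborhood $N\subset J^*$, missing the $\alpha_i$, with $H_2(N;\K)=0$ for all $\K$. By \eqref{alex}, $C=N\setminus\beta$ has two ends and satisfies \eqref{hyp} over every $\K$. In particular $H_1(C;\Z)$ is torsion-free. Label the end at $\beta$ by $-$, and apply Theorem \ref{split} with $G=1$. We get $U$, $X_\pm$ and $\Gamma=\Gamma_-*_S\Gamma_+$.

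The space $U$ is acyclic over $\Z$. To see this, we use the theorem of Howie and Schneebeli \cite{HS}: a map of projective modules over the group algebra of a locally indicable group is injective if it is injective after augmentation. Hence the vanishing of $H_2(\,\cdot\,;\K)$ passes from a noncompact generalized $3$-manifold to any regular cover with locally indicable deck group.

Let $\kappa\in H^1(Z;\Z)$ be dual to $\sigma$. It defines an infinite cyclic cover of $N$, which has $H_2=0$ and in which $\beta$ lifts to a line. By \eqref{alex}, the complement of that line also has $H_2=0$, and $U$ covers this complement. So $H_2(U;\K)=0$ for all $\K$. Then $U$ has one end, and the torsion group $H_1(U;\Z)$ is zero. In particular $S$ is a closed aspherical surface group.

Put
$$
Z_\inn=(\beta\cup X_-)\cup_{X_-}U/\Gamma_-,\qquad Z_\out=((Z\setminus N)\cup X_+)\cup_{X_+}U/\Gamma_+.
$$
Let $\pi_\inn$ and $\pi_\out$ be the orbifold fundamental groups of these spaces, modulo the normal closures of the images of $\rad(C)$ and, for $Z_\out$, of $\rad(C_0')$. Van Kampen's theorem gives a homomorphism $\pi_1^{orb}(Z)\to\pi_\out*_S\pi_\inn$ to the pushout. Since $K\subset Z$,
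\begin{equation}\label{dead}
\mu_1=1\ \text{ in }\ \pi_\out*_S\pi_\inn.
\end{equation}

\begin{proposition}\label{finite}
{\em(1)} Let $\pi$ be $\pi_\out$ or $\pi_\inn$. Then $\pi$ is finitely generated. For any generators $g_1,\dots,g_n$, the $\Q\pi$-chain complex of the corresponding space is equivalent to a complex $P\to\Q\pi^n\to\Q\pi$. This complex is exact in the middle, its second map is given by the $g_k-1$, and $P$ is finitely generated projective.

{\em(2)} The map $H^2(Z_\out;M)\to H^2(S;M)$ is onto for every $\Q\pi_\out$-module $M$.

{\em(3)} For a unitary character $\psi$ of $\pi$, let $\rk(\psi)=\dim\Hom_\pi(P,\C_\psi)$. For $\pi_\inn$ this number is constant. For $\pi_\out$,
$$
D(\psi):=\rk(1)-\rk(\psi)\geq\#\{i:\psi(\mu_i)\neq1\}.
$$
\end{proposition}

\begin{proof}
By Theorem \ref{split}, $H^*_\infty(Z_\inn;M)=H^*(S;M)$ and $H^*_\infty(Z_\out;M)=H^*(S;M)\oplus H^*(S';M)$.

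(1) These functors commute with direct limits in $M$, and by duality so does $H^*_c$. By \eqref{ends}, so does $H^*$. Brown's criterion \cite{Br} shows that the chain complex is equivalent to one of finite type. In particular $\pi$ is finitely generated. The $\pi$-cover has $H_1(\,\cdot\,;\Q)=0$. Map the complex $\Q\pi^n\to\Q\pi$ to the chain complex. The mapping cone has finite type, no homology below degree $2$, and no cohomology above degree $2$. It is therefore equivalent to a finitely generated projective module in degree $2$.

(2) In \eqref{ends}, the summand $H^2(S';M)$ maps onto $H^3_c(Z_\out;M)\cong H_0(Z_\out;M)$, because a $0$-cycle can be pushed out the corresponding end. The claim follows by exactness.

(3) By \eqref{ends} and duality, the Euler characteristic with coefficients in $\C_\psi$ is half that of $H^*_\infty$. For $S$ the latter is independent of $\psi$. For $S'$ it is the Euler characteristic of the underlying surface, minus the number of cone points at which $\psi$ is nontrivial.

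If $\psi(\mu_i)\neq1$, then $\psi$ is nontrivial at a cone point of order dividing $m_i$. The product of the values of $\psi$ on the standard cone generators is $1$, and the $m_i$ are coprime. So there are at least two such cone points for each such $i$.
\end{proof}

Set $\theta_i=\pi\lfloor m_i/2\rfloor/m_i$, where here $\pi$ is the number. These angles lie in $[\pi/3,\pi/2]$ and are not all equal to $\pi/3$. Hence
\begin{equation}\label{sign}
\operatorname{sign}\sin(s_1\theta_1+s_2\theta_2+s_3\theta_3)=-s_1s_2s_3\qquad\text{for all }s_i=\pm1.
\end{equation}

\begin{proposition}\label{homology}
The group $S$ has standard generators $a_1,b_1,\dots,a_{g-1},b_{g-1},\lambda,t$, with relator $r=\prod[a_k,b_k]\cdot[\lambda,t]$, for which the following hold.
\begin{itemize}
\item[(1)] $t=0$ in $H_1(\pi_\inn;\Z)$, and $t=\mu_1+\mu_2+\mu_3$ in $H_1(\pi_\out;\Z)$.
\item[(2)] $H^2(Z_\inn;\R)=0$ and $H^2(Z_\out;\R)\cong H^2(S;\R)$. The images of $H^1(\pi_\out;\R)$ and $H^1(\pi_\inn;\R)$ span the annihilator of $t$ in $H^1(S;\R)$. Moreover, $\kappa(\lambda)\neq0$.
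\item[(3)] There are unitary characters $\psi$ of $\pi_\out$ and $\psi'$ of $\pi_\inn$ which agree on all standard generators other than $t$, with $\psi(\mu_i)=e^{2\ii\theta_i}$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $U$ is $\Z$-acyclic, there are Mayer--Vietoris sequences with arbitrary constant coefficients for $N$ and for the underlying space of $Z$. The first gives $H_2(S;\K)\cong H_2(Z_\inn;\K)\oplus H_2(\Gamma_+;\K)$. The last summand is nonzero, because $X_+$ carries the generator of $H_2(C;\K)$. So $S$ is orientable and $H_2(Z_\inn;\K)=0$.

The second sequence is
$$
0\to H_2(S)\to H_2(Z_\out)\oplus H_2(Z_\inn)\to H_2(Z)\to H_1(S)\to H_1(Z_\out)\oplus H_1(Z_\inn).
$$
Let $c\in H_1(S;\Z)$ be the image of $\sigma$. If a prime divided $c$, then modulo that prime $\sigma$ would come from $Z_\out$. But $Z_\out$ maps to $Z\setminus\beta$, and $\sigma\cdot\beta=1$. So $c$ is primitive.

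The class $c$ bounds a chain in $Z_\inn$ and a chain in $Z_\out$, and these two chains together represent $\sigma$. The chain in $Z_\out$ therefore has intersection number $1$ with each of the three singular lines through $K$, and $0$ with all other singular components. With a suitable sign, $c$ thus satisfies the equations in (1).

The restriction of $\kappa$ to $S$ is nonzero. Otherwise we could glue $\kappa$ on $Z_\inn$ to $0$ on $U/\Gamma_+$ and obtain a compactly supported class on $N$ which is nonzero on $\beta$, whereas $H^1_c(N;\Q)=0$. So we can extend $c$ to a symplectic basis in which the class dual to $c$ has nonzero value under $\kappa$. Realize this basis by standard generators, with $t$ representing $c$. The rest of (2) follows from the second sequence and $H_2(Z;\Q)=\Q\sigma$.

For (3), let $L$ be the union of $\beta$ and the three proper lines formed by the $\alpha_i$ and the $\gamma_j$. By \eqref{alex}, the only rational relation among the four meridians in $H_1(X\setminus L)$ is that their sum vanishes. So there is a character $\psi$ of $\pi_1^{orb}(X^*\setminus\beta)$ with $\psi(\mu_i)=e^{2\ii\theta_i}$. It kills both radicals, since $H_1(C_0';\Z)$ and $H_1(C;\Z)$ are torsion-free. Hence it defines a character of $\pi_\out$.

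The characters of $S$ which are trivial on $t$ form a connected torus. By (2), each is a product of exponentials of real classes on $\pi_\out$ and on $\pi_\inn$. Apply this to the character which is trivial on $t$ and agrees with $\psi$ on the other standard generators. Real classes vanish on the $\mu_i$, so (3) follows.
\end{proof}

\section{Counting representations}

We regard $SU(2)$ as the unit quaternions, with Lie algebra $\fg=\im\HH$ and maximal torus $T\subset\C$. The group $SU(2)$ acts on spaces of representations by conjugation.

Let $\pi$ be $\pi_\out$ or $\pi_\inn$. Write $\pi=F/W$ with $F$ free of finite rank $n$, and let $P$ be as in Proposition \ref{finite}. Then the boundary map sends $P$ onto $W^{ab}\otimes\Q$. Fix a homomorphism $\chi_0:F\to T$ with $\chi_0(W)\subset\{\pm1\}$. Let $R$ be the connected component of $\chi_0$ in the compact real algebraic set
$$
\{\rho\in\Hom(F,SU(2)):\rho|_W=\chi_0|_W\}\subset SU(2)^n.
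$$
Each $\rho\in R$ induces a representation $\pi\to SO(3)$, and hence a $\pi$-module $\fg_\rho$. The $T$-fixed points of $R$ are homomorphisms $\chi:F\to T$. The product of two of them is a character of $\pi$, and so is their quotient. For $w\in W$ put $\ell_w(\rho)=\im(\chi_0(w)\rho(w))$.

\begin{lemma}\label{chart}
Over an invariant neighborhood of $R$ in $SU(2)^n$ there is an equivariant vector bundle $E$, with $E_\rho=\Hom_\pi(P,\fg_\rho)$ for $\rho\in R$. It has an equivariant section $f$ with zero set $R$, whose derivative along $R$ is the coboundary map $\fg^n\to E_\rho$.

If $p\in P$ has boundary $[w]$, then evaluation at $p$ extends to an equivariant bundle map $E\to\fg$ which sends $f$ to $\ell_w+O(|f|^2)$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal of polynomial functions generated by the components of all the $\chi_0(w)\rho(w)-1$ with $w\in W$. Let $\delta$ be the sum of the absolute values of finitely many generators of $I$. The real parts of these quaternions lie in $I^2$. Modulo $I^2$, the assignment $w\mapsto\ell_w$ is additive and compatible with conjugation. So it is a $\Q\pi$-linear function on $W^{ab}\otimes\Q$.

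Write $P$ as the image of an idempotent matrix $e$ on $\Q\pi^m$. The images of the basis vectors have boundaries $q_k[w_k]$, with $q_k\in\Q$ and $w_k\in W$, and these generate $W^{ab}\otimes\Q$. Put $v=(q_k\ell_{w_k})\in\fg^m$. The components of $v$ generate $I/I^2$. So $\delta\leq\mathrm{const}\,(|v|+\delta^2)$, and $\delta$ is comparable to $|v|$ near $R$.

Lift $e$ to a matrix over $\Q F$, and let $e(\rho)$ be its action on $\fg^m$. Then $e(\rho)^2-e(\rho)=O(\delta)$ and $e(\rho)v=v+O(\delta^2)$. Let $E$ be the image of the spectral projection of $e(\rho)$ for the eigenvalues near $1$, and let $f$ be the projection of $v$. Then $f=v+O(\delta^2)$. All the assertions follow, once the coordinates of $p$ are also lifted to $\Q F$.
\end{proof}

At a fixed point $\chi$ we have $E_\chi=\Hom_\pi(P,\R)\oplus\Hom_\pi(P,\C_{\chi^2})$. The first summand is independent of $\chi$, and the second is complex. A choice of orientation of the first therefore gives each $E_\chi$ a {\it standard orientation}. We write $D(\psi)=\rk(1)-\rk(\psi)$ for either group $\pi$. Call a function on the fixed points {\it linear} if, after multiplication by a generator of $H^2(BT)$, it is the restriction of a class in $H^2_T(R;\Q)$.

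\begin{lemma}\label{orient}
The bundle $E$ has an orientation which at each fixed point $\chi$ is $(-1)^{D(\chi\bar\chi_0)}$ times the standard one. Moreover, $D(\chi\bar\chi_0)+D(\chi\chi_0)=D(\chi_0^2)$, and the function $\chi\mapsto D(\chi\bar\chi_0)$ is linear.
\end{lemma}

\begin{proof}
For $(\rho_1,\rho_2)\in R\times R$, let $\pi$ act on $\HH$ by $h\mapsto\rho_1(g)h\rho_2(g)^{-1}$. Let $\mathcal E$ be the bundle with fiber $\Hom_\pi(P,\HH)$. On the diagonal it is the sum of $E$ and a trivial bundle.

When $\rho_1$ is a fixed point, left multiplication by $\ii$ is a complex structure $J_L$ on the fiber. When $\rho_2$ is a fixed point, right multiplication gives a complex structure $J_R$. So $\mathcal E$ is orientable on $\{\chi_0\}\times R$ and on $R\times\{\chi_0\}$, and hence on $R\times R$.

At a pair $(\chi_1,\chi_2)$ of fixed points, $\HH=\C\oplus\C\mathbf j$ is the sum of the characters $\chi_1\bar\chi_2$ and $\chi_1\chi_2$. The structures $J_L$ and $J_R$ agree on the first summand and are opposite on the second. The rank of $\mathcal E$ is constant, so
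$$
\rk(\chi\bar\chi_0)+\rk(\chi\chi_0)=\rk(1)+\rk(\chi^2)=\rk(1)+\rk(\chi_0^2).
$$
This is the stated identity.

Transport the $J_L$-orientation from $(\chi_0,\chi_0)$ to $(\chi_0,\chi)$. Change to the $J_R$-orientation, transport it to $(\chi,\chi)$, and change back to $J_L$. The total sign is $(-1)^{\rk(\chi\chi_0)+\rk(\chi^2)}=(-1)^{D(\chi\bar\chi_0)}$. This proves the first assertion.

Finally, $T$ acts on the complex bundle $(\mathcal E|_{R\times\{\chi_0\}},J_R)$ by left multiplication. The sum of its weights at $\chi$ is
$$
\rk(\chi\bar\chi_0)-\rk(\chi\chi_0)=D(\chi_0^2)-2D(\chi\bar\chi_0).
$$
So its equivariant first Chern class shows that $D(\chi\bar\chi_0)$ is linear.
\end{proof}

\noindent{\bf Proof of Theorem \ref{orb}}

\vspace{1mm}

We keep the assumption $\mu_1=1$ of Section 4. Unprimed symbols now refer to $\pi_\out$ and primed ones to $\pi_\inn$.

\vspace{1mm}

{\bf Step 1}: {\it The base point.} Choose free groups $F$ and $F'$ whose bases contain the $2g$ standard generators of $S$. Let $\mathcal H$ be the space of pairs of real classes on $\pi_\out$ and $\pi_\inn$ which agree on $S$. All such classes vanish on $t$, and $\kappa(\lambda)\neq0$. So we can choose basis elements $x_1,\dots,x_b$ of $F$ or $F'$, different from $t$, such that evaluation at $\lambda,x_1,\dots,x_b$ is an isomorphism $\mathcal H\to\R^{b+1}$.

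Modify the characters of Proposition \ref{homology}(3) by an element of $\mathcal H$, so that they take the value $-1$ on $\lambda$ and $1$ on the $x_k$. Choose square roots $\chi_0:F\to T$ and $\chi_0':F'\to T$ which are $1$ on the $x_k$ and agree on the standard generators other than $t$. Put $\zeta_0=\chi_0'(t)^{-1}\chi_0(t)$. By Proposition \ref{homology}(1),
$$
\zeta_0=\pm e^{\ii(\theta_1+\theta_2+\theta_3)}\neq\pm1.
$$
Choose the common value $\chi_0(\lambda)=\pm\ii$ to be the direction of $\im\zeta_0$. We obtain $R,E,f$ and $R',E',f'$ from Lemma \ref{chart}.

Lift each $\mu_i$ to $F$. Its image in $SO(3)$ has order dividing $m_i$, so the conjugacy class of $\rho(\mu_i)$ is constant on $R$. This class is noncentral.

\vspace{1mm}

{\bf Step 2}: {\it Removing a redundant equation.} The map from the chain complex of $S$ to that of $Z_\out$ may be taken to be the obvious one in degrees $0$ and $1$. It sends the $2$-cell to an element $p\in P$ with boundary $[r]$.

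Evaluation at $p$ maps $E_\rho$ onto $\fg$. Indeed, its image contains the coboundaries in the complex of $S$, because the standard generators are part of a basis of $F$. Its image also maps onto $H^2(S;\fg_\rho)$ by Proposition \ref{finite}(2).

Let $E^0\subset E$ be the kernel of the extended evaluation map, and let $f^0$ be the orthogonal projection of $f$ to $E^0$, for an invariant metric. If $f^0(\rho)=0$ and $\rho(r)=1$, then $f(\rho)=O(|f(\rho)|^2)$ by Lemma \ref{chart}. After shrinking the neighborhood of $R$, this forces $\rho\in R$.

\vspace{1mm}

{\bf Step 3}: {\it Twisted matching.} Let $\mathcal A$ be the set of pairs $(\rho,\rho')$ in the neighborhoods of $R$ and $R'$ which satisfy the following conditions. They agree on the standard generators other than $t$, they take the value $1$ on the $x_k$, and
$$
\zeta:=\rho'(t)^{-1}\rho(t)\neq\pm1,\qquad \rho(\lambda)=\im\zeta/|\im\zeta|.
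$$
With $\zeta$ and the remaining free values as coordinates, $\mathcal A$ is an invariant open subset of some $SU(2)^a$. Since $\zeta$ commutes with $\rho(\lambda)$, we have $\rho(r)=\rho'(r)$ on $\mathcal A$. By Step 2, the zero set of the section $(f^0,f')$ of $E^0\oplus E'$ is therefore $\mathcal M=\mathcal A\cap(R\times R')$.

The set $\mathcal M$ is compact. Otherwise it would have a limit point in $R\times R'$ with $\zeta=\pm1$. The two induced representations in $SO(3)$ would then agree on $S$. They would define a representation of $\pi_\out*_S\pi_\inn$ which is nontrivial on $\mu_1$, contrary to \eqref{dead}.

\vspace{1mm}

{\bf Step 4}: {\it The fixed points.} Let $(\chi,\chi')\in\mathcal M$ be fixed by $T$. The $T$-fixed part of the derivative of $(f^0,f')$ is the same linear map at all such points. Its domain consists of pairs $(z,z')$ of real $1$-cochains which agree on the standard generators other than $t$ and vanish on $\lambda$ and the $x_k$. It sends such a pair to the pair of coboundaries.

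This map is an isomorphism. A pair in its kernel consists of cocycles, and these vanish on $t$ by Proposition \ref{homology}(1). So the pair lies in $\mathcal H$, and it is zero. For surjectivity, Proposition \ref{homology}(2) shows that every element of the fixed part of $E^0\oplus E'$ is a pair of coboundaries. By the same proposition, we can add cocycles so that the primitives agree on the standard generators other than $t$. We then add an element of $\mathcal H$ to make them vanish on $\lambda$ and the $x_k$.

So the fixed points are finite in number and nondegenerate in the fixed directions. Comparing dimensions gives $a=\rk(1)-1+\rk'(1)$. The moving part of $T\mathcal A$ has complex rank $a$. The moving part of $E^0\oplus E'$ has complex rank $\rk(\chi_0^2)-1+\rk'(1)$, by Proposition \ref{finite}(3). The torus acts on both with one and the same weight. Hence
$$
\dim\mathcal A-\operatorname{rank}(E^0\oplus E')=2d,\qquad d=D(\chi_0^2)\geq3.
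$$

Define $s_i=\pm1$ by $\chi(\mu_i)=\chi_0(\mu_i)^{s_i}$, and define $\epsilon=\pm1$ by $\chi(\lambda)=\epsilon\ii$. The character $\chi\bar\chi_0$ takes the value $e^{\ii(s_i-1)\theta_i}$ on $\mu_i$. By Proposition \ref{homology}(1), $\zeta=\pm e^{\ii\sum s_i\theta_i}$, with the same sign at all fixed points. Since $\epsilon\ii$ is the direction of $\im\zeta$, equation \eqref{sign} shows that
\begin{equation}\label{const}
\epsilon\,s_1s_2s_3\ \text{ has the same value at all fixed points.}
\end{equation}

Put $\nu=D(\chi\bar\chi_0)-\#\{i:s_i=-1\}$. Proposition \ref{finite}(3), applied to $\chi\bar\chi_0$ and to $\chi\chi_0$, together with the identity in Lemma \ref{orient}, gives $0\leq\nu\leq d-3$. At the base point $\nu=0$.

\vspace{1mm}

{\bf Step 5}: {\it Localization.} Orient $E^0\oplus E'$ by Lemma \ref{orient}. Since $\mathcal M$ is compact, the section defines a compactly supported $T$-equivariant Euler class on $\mathcal A$. Its product with a class of degree less than $2d$ has integral zero.

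The functions $s_i$ and $\epsilon$ are restrictions of classes of degree $2$. These classes are pulled back from $S^2$ by the equivariant maps which give the axes of $\rho(\mu_i)$ and $\rho(\lambda)$. By Lemma \ref{orient}, $\nu$ is also the restriction of a class of degree $2$. All these classes extend over a neighborhood of $\mathcal M$. Therefore
$$
\epsilon\prod_{k=1}^{d-3}(k-\nu)
$$
is the restriction of a class of degree $2d-4$.

Apply the localization theorem \cite{AB}. By Step 4 and Lemma \ref{orient}, each fixed point contributes with the sign $(-1)^{D(\chi\bar\chi_0)}=(-1)^\nu s_1s_2s_3$, up to a common nonzero factor. Hence
$$
0=\sum_{(\chi,\chi')}(-1)^\nu s_1s_2s_3\,\epsilon\prod_{k=1}^{d-3}(k-\nu)=(d-3)!\sum_{\nu=0}s_1s_2s_3\,\epsilon.
$$
The last sum includes the base point, and by \eqref{const} all its terms are equal. So it is nonzero, a contradiction. Thus $\mu_1\neq1$. The same argument applies to $\mu_2$ and $\mu_3$. \qed

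\end{document}
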